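\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\depth}{depth}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\BH}{\mathbb H^3}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\cirC}{\mathring C}

\begin{document}

\title{An Ehrenpreis theorem for hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

The purpose of this paper is to show that all finite-volume hyperbolic 3-manifolds look alike, once one passes to finite covers and discards an arbitrarily small part.

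A principle of Thurston holds that the volume of a hyperbolic 3-manifold measures its topological complexity. Gabai, Meyerhoff and Milley \cite{GMM} state it as the Hyperbolic Complexity Conjecture, which asks that the manifolds of low volume all come from a few simple ones by Dehn filling. Their Mom-$n$ manifolds, among them the Whitehead link complement, are the proposed list. Any such list must grow with the volume. But volume is multiplicative under covers, so one may ask whether a single manifold accounts for all the others once finite covers are allowed.

In dimension two this is the Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM} (see \cite{Lu} for an effective version): any two closed hyperbolic surfaces have finite covers that are $(1+\ep)$-bilipschitz. In dimension three the same statement is false, since by Mostow rigidity such covers would be isometric. Francaviglia, Frigerio and Martelli \cite{FFM} were led to look for a three-dimensional substitute in their study of volume and complexity. In geometric terms the question is the following.

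\begin{problem} How similar can finite covers of two incommensurable hyperbolic 3-manifolds be?
\end{problem}

Throughout, hyperbolic 3-manifolds are connected, orientable, complete and of finite volume, and their finite covers are connected.

\begin{definition} A local diffeomorphism has \emph{distortion at most $K$} if it multiplies the length of every tangent vector by a factor in $[1/K,K]$. If $A$ is open in the hyperbolic 3-manifold $M$, let $\depth_A(x)$ be the distance from $x$ to $M-A$. We call $A$ \emph{$\ep$-full} if
$$\Vol\{x\in M:\depth_A(x)\le 1/\ep\}\le \ep\,\Vol(M).$$
\end{definition}

\begin{theorem}\label{main} Let $M_1,\dots,M_k$ be hyperbolic 3-manifolds, closed or cusped, and let $\ep>0$. There are finite covers $M_j'\to M_j$ and $\ep$-full open sets $A_j\subset M_j'$ such that any two of the $A_j$ are related by a diffeomorphism of distortion at most $1+\ep$.

If the $M_j$ are closed, the components of the $A_j$ can be taken to be $\pi_1$-injective open handlebodies with quasiconvex fundamental groups.
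\end{theorem}

\begin{remarks} i) Neither error can be removed. In general one cannot have $A_j=M_j'$, and one cannot have distortion $1$. See \S 6.

ii) Fullness says that the $A_j$ have a small frontier as well as a small complement. If only a small complement were required, unions of tiny balls would do.
\end{remarks}

Theorem \ref{main} has a combinatorial form.

\begin{corollary}\label{triangulations} Let $M$ and $N$ be closed hyperbolic 3-manifolds, $\tau$ a simplicial geodesic triangulation of $M$, and $\ep>0$. There are finite covers $M'$ and $N'$ and a triangulation $\sigma$ of $N'$ such that $\sigma$ and the lift of $\tau$ to $M'$ have isomorphic subcomplexes, each containing all but a fraction $\ep$ of the tetrahedra.
\end{corollary}

It also turns Thurston's principle into an algebraic identity. The \emph{presentation length} $T(G)$ of a group is the minimum of $\sum_r\max(|r|-2,0)$ over its finite presentations, where $r$ runs over the relators. Yoshida \cite{Yo} defined the \emph{stable presentation length} $T_\infty(G)$ as the infimum of $T(H)/[G:H]$ over subgroups of finite index. For hyperbolic 3-manifolds it is known to be comparable to the volume; see \cite{Co}, \cite{DP} and \cite{Yo}.

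\begin{corollary}\label{length} There is a constant $\kappa\ge 1/\pi$ such that $T_\infty(\pi_1M)=\kappa\,\Vol(M)$ for every closed hyperbolic 3-manifold $M$.
\end{corollary}

We do not determine $\kappa$.

The proof of Theorem \ref{main} for two closed manifolds $M$ and $N$ runs as follows. Ergodic theory gives a map of small distortion from most of a cover of $M$ to $N$. This map is not a covering. If one passes to a cover of $N$ to repair it, a new defect appears on the side of $M$, and the process does not stop. To stop it we find, in a cover of $N$, a union of handlebodies which fills almost everything and whose fundamental groups nevertheless form a malnormal quasiconvex collection. Since these groups are free, a partial covering of the handlebodies can be completed. Since they are malnormal and quasiconvex, every sufficiently deep regular cover of the handlebodies is induced by a cover of the whole manifold. These properties survive transplantation to $M$, so the same cover can be induced on both sides.

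Several ingredients come from earlier work. Bowen \cite{Bo} showed that free groups of isometries can be perturbed to lie virtually in a given uniform lattice. The approximation property we use is Kechris's property MD \cite{Ke}, proved for virtually fibered groups by Bowen and Tucker-Drob \cite{BT}. Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} used it to show that the stable integral simplicial volume of a closed hyperbolic 3-manifold is its simplicial volume. Lemma \ref{approximate} is a geometric form of this circle of ideas. The use of the Malnormal Special Quotient Theorem to prescribe covers of subspaces is due to Wise \cite{Wi}. The main new point is Proposition \ref{full flexible}, which provides the handlebodies.

In \S 1 we define flexible sets and show that their covers can be prescribed. We construct full flexible sets in \S 2 and transplant them in \S 3. Theorem \ref{main} is proved in \S 4 and the corollaries in \S 5. In \S 6 we look at the Whitehead link complement.

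\section{Definitions and first lemmas}

A covering of a possibly disconnected space has \emph{degree $d$} if every fiber has exactly $d$ points.

\begin{lemma}\label{lifting} Let $U\subset M$ be open, let $f:U\to N$ have distortion at most $2$, and suppose $\depth_U(x)>R$. Let $\tilde f$ be a lift of $f$ to the ball $B(\tilde x,R)\subset\BH$, where $\tilde x$ lies over $x$. Then $\tilde f$ has a $2$-Lipschitz inverse branch on $B(\tilde f(\tilde x),R/2)$ taking the center to $\tilde x$, and $\tilde f$ is a $2$-bilipschitz embedding on $B(\tilde x,R/4)$.
\end{lemma}

\begin{proof} Radial geodesics of length less than $R/2$ lift, since their lifts have length less than $R$. This defines the inverse branch $g$. By uniqueness of lifts, $g\tilde f$ is the identity on $B(\tilde x,R/4)$.
\end{proof}

\begin{lemma}\label{fullness} Let $\delta\le1/2$.

i) The preimage of a $\delta$-full set in a finite cover is $\delta$-full. The intersection of two $\delta$-full sets is $2\delta$-full.

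ii) If $A\subset M$ and $B,B'\subset N$ are $\delta$-full and $\phi:A\to B$ is a diffeomorphism of distortion at most $2$, then $\phi^{-1}(B\cap B')$ is $200\delta$-full.
\end{lemma}

\begin{proof} Part (i) is immediate. In (ii) we have $\Vol(N)\le2\Vol(B)\le16\Vol(M)$. If $\depth_A(x)$ and $\depth_{B'}(\phi x)$ exceed $1/\delta$, then $x$ has depth at least $1/(2\delta)$ in $\phi^{-1}(B\cap B')$. The other points have volume at most $\delta\Vol(M)+8\delta\Vol(N)\le129\delta\Vol(M)$.
\end{proof}

\begin{definition} An open subset $A$ of a closed hyperbolic 3-manifold $N$ is \emph{flexible} if
\begin{enumerate}
\item $A$ has finitely many components, each diffeomorphic to the interior of a handlebody, possibly a ball;
\item each component is $\pi_1$-injective, with quasiconvex image;
\item no nontrivial element of $\pi_1N$ preserves two different components of the preimage of $A$ in $\BH$;
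\item $A$ is disjoint from a fiber of some fibration of $N$ over the circle.
\end{enumerate}
\end{definition}

Condition (3) says that the fundamental groups of the components form a malnormal collection.

\begin{lemma}\label{permanence} Flexibility is preserved by taking the preimage in a finite cover, by discarding components, and by deleting finitely many disjoint properly embedded discs from the handlebodies.
\end{lemma}

\begin{proof} The first two assertions are clear. In the third, the new groups are the vertex groups of free splittings of the old ones. They are therefore quasiconvex, and they form a malnormal collection because the edge groups are trivial.
\end{proof}

We need the following deep results.

\begin{theorem}\label{quoted} Let $N$ be a closed hyperbolic 3-manifold and $G=\pi_1N$.

i) (Agol \cite{Ag}) $N$ has a finite cover which fibers over the circle, and $G$ is virtually compact special.

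ii) (Wise \cite{Wi}; see also \cite{AGM}) Let $P_1,\dots,P_m$ be a malnormal collection of quasiconvex subgroups of $G$. There are finite-index subgroups $\dot P_i<P_i$ with the following property. If $P_i'<\dot P_i$ is a finite-index normal subgroup of $P_i$ for each $i$, then $\bar G=G/\langle\!\langle P_1',\dots,P_m'\rangle\!\rangle$ is virtually special, hence residually finite, and each $P_i/P_i'$ injects in $\bar G$.
\end{theorem}

The injectivity in (ii) is the Dehn filling theorem of Osin \cite{Os} and Groves--Manning \cite{GM}. It holds once the $P'_i$ avoid a certain finite subset of $G-\{1\}$, which is arranged by shrinking the $\dot P_i$.

\begin{lemma}\label{prescribe} Let $A\subset N$ be flexible, and let $P_i$ be the fundamental groups of its components $V_i$. Let $P_i'<\dot P_i$ be finite-index normal subgroups of the $P_i$. For every sufficiently divisible $d$ there is a degree $d$ cover of $N$ in which every component over $V_i$ is the cover of $V_i$ corresponding to $P_i'$.
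\end{lemma}

\begin{proof} Choose a finite quotient of $\bar G$ in which all the finite groups $P_i/P_i'$ inject. The corresponding regular cover of $N$ induces the required covers of the $V_i$. The preimage of $A$ in it misses a connected fiber. The cyclic covers dual to that fiber are connected, have every degree, and are trivial over the preimage of $A$.
\end{proof}

\begin{corollary}\label{matching} i) Suppose that $A_j\subset N_j$, $1\le j\le k$, are flexible, and that each $A_j$ is a finite degree covering of the same manifold $W$. Then there are finite covers of the $N_j$ in which the preimages of the $A_j$ are isomorphic as coverings of $W$.

ii) Suppose that $A\subset N$ is flexible and $A^+\to A$ is a covering of finite degree $d$. Then $N$ has a cover, of some finite degree $m$, in which the preimage of $A$ maps to $A$ through a covering of $A^+$ of degree $m/d$.
\end{corollary}

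\begin{proof} i) Let $e_j$ be the degree of $A_j\to W$. For each component $V$ of $W$ choose a finite-index normal subgroup $Q_V$ of $\pi_1V$ which lies in the group $\dot P$ of every component over $V$ of every $A_j$. Apply Lemma \ref{prescribe} to the subgroups $Q_V$, with degrees $d_j$ such that $D=d_je_j$ is independent of $j$. Over $V$, each preimage consists of $D/[\pi_1V:Q_V]$ copies of the cover corresponding to $Q_V$.

ii) Apply Lemma \ref{prescribe} with subgroups $P_i'$ that act trivially on the fibers of $A^+$, and let $\hat A$ be the preimage of $A$. The fiber product $\hat A\times_AA^+$ is a disjoint union of $d$ copies of $\hat A$. So is the preimage of $\hat A$ in the $d$-fold cyclic cover dual to a fiber missing $\hat A$. Now project the fiber product to $A^+$.
\end{proof}

\section{Flexible sets in fibered manifolds}

This section is devoted to the following result.

\begin{proposition}\label{full flexible} For every $\ep>0$, every closed hyperbolic 3-manifold $N$ has a finite cover containing an $\ep$-full flexible set.
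\end{proposition}

By Theorem \ref{quoted} we may assume that $N$ is the mapping torus of a pseudo-Anosov map $\psi$ of a closed surface $\Sigma$. Give $\Sigma$ the singular flat metric in which $\psi$ multiplies horizontal lengths by $\lambda>1$ and vertical lengths by $1/\lambda$. There are no horizontal or vertical saddle connections, and every infinite half-leaf of either foliation is dense \cite{FLP}. The \emph{slope} of a straight segment is always taken in absolute value. Thus $\psi$ divides slopes by $\lambda^2$.

Let $F=\pi_1\Sigma$, and write $\psi$ also for a fixed lift to the CAT(0) universal cover $\tilde\Sigma$. This lift normalizes $F$ and takes geodesics to geodesics. Identify $\BH$ with $\tilde\Sigma\times\BR$ so that $\pi_1N$ is generated by $F$ and $t(z,u)=(\psi z,u-1)$.

By \cite{Ma} there is a nonsingular simple closed geodesic $\alpha$ in $\Sigma$. Let $\beta$ be an image of $\alpha$ under a power of $\psi$ which crosses $\alpha$. A \emph{line} is a component of the preimage in $\tilde\Sigma$ of $\alpha$ or of $\beta$. A line bounds two convex half-planes. A complete geodesic which crosses a line transversely goes arbitrarily far into both half-planes, since distance to the line is a convex function.

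Implied constants in this section depend only on $N$ and the choices just made.

\begin{lemma}\label{walls} For every large integer $h$ there are a characteristic subgroup $F'<F$ of finite index $n$ and a nonempty $F'$-invariant family of lines, called \emph{walls}, such that

i) the walls project to closed curves in $\tilde\Sigma/F'$ of total length $O(h\lambda^{-h}n)$;

ii) every wall is crossed by another wall;

iii) every saddle connection in $\tilde\Sigma$ of slope $\ge\lambda^{2h}$ or $\le\lambda^{-2h}$ crosses a wall transversely.
\end{lemma}

\begin{proof} We first reduce (ii) and (iii) to a hitting problem. Fix $c_0>0$ less than the length of every saddle connection. The segments in $\Sigma$ of length $c_0$ and slope at least $1$ which start at a singular point form a compact family. Each of them, together with all nearby ones, crosses a small nonsingular rectangle from one horizontal side to the other. So finitely many rectangles $Q$, with horizontal and vertical sides, serve for the whole family.

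Every sufficiently long and sufficiently nearly horizontal nonsingular segment crosses each such $Q$ from one vertical side to the other. Otherwise a limit of counterexamples would be a horizontal geodesic ray. This ray meets at most one singular point, so its tail is a dense half-leaf. It therefore crosses $Q$ through the interior, and so do nearby segments, a contradiction. Now $\psi^h(\alpha)$ has length comparable to $\lambda^h$ and slope tending to $0$. Hence for some $c>0$ and all large $h$ it crosses each $Q$ in this way at least $s=\lfloor c\lambda^h\rfloor$ times.

Choose a lift $\tilde Q$ of $Q$ such that $\psi^{-h}\tilde Q$ meets a fixed compact fundamental domain of $F$. Since $\tilde Q$ is convex, there are $s$ distinct lines $w$ covering $\alpha$ such that $\psi^hw$ crosses $\tilde Q$ between its vertical sides. Call this set of lines a \emph{packet}. If a saddle connection $e$ has slope at least $\lambda^{2h}$, then $\psi^he$ has slope at least $1$, so it crosses an $F$-translate of some $\tilde Q$ between its horizontal sides. Therefore $e$ crosses every line in an $F$-translate of a packet.

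Exchanging horizontal with vertical and $h$ with $-h$, and decreasing $c$ if necessary, we obtain packets for the saddle connections of slope at most $\lambda^{-2h}$. We add two more packets. Fix crossing lines $w_\alpha$ and $w_\beta$ covering $\alpha$ and $\beta$, with stabilizers generated by $a$ and $b$, and take $\{a^iw_\beta\}_{1\le i\le s}$ and $\{b^iw_\alpha\}_{1\le i\le s}$.

There are $O(1)$ packets. Each consists of $s$ lines which cover the same curve and pass within distance $O(s)$ of a base point. Conditions (ii) and (iii) hold provided that every $F$-translate of every packet contains a wall.

Next we separate the lines of each packet in a cover of degree polynomial in $s$, by the method of \cite{BR}. A generator $a_w$ of the stabilizer of a line $w$ in a packet has word length $O(s)$. If $w\ne w'$ lie in the same packet, then $[a_w,a_{w'}]\neq1$, because a simple closed curve generates a malnormal subgroup of $F$. Fix an embedding $F<GL_r(\BZ)$; one exists since $F$ lies in a right-angled Coxeter group \cite{Sc}. For each such pair choose a nonzero entry of $[a_w,a_{w'}]-I$. The product of these $O(s^2)$ integers has absolute value $e^{O(s^3)}$. By Chebyshev's estimate, some prime $p=O(s^3)$ does not divide it.

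Let $F_1$ be the kernel of reduction mod $p$ on $F$. Its index is $q=O(s^{3r^2})$. If $w'\in F_1w$, then $a_w$ and $a_{w'}$ commute mod $p$. So the lines of a packet lie in $s$ different $F_1$-orbits. As $F_1$ is normal, the same holds for every translate of a packet.

Select the $F_1$-orbits of lines independently, each with probability
$$\theta=(3r^2+1)\frac{\log s}{s}=O(h\lambda^{-h}).$$
A given translate of a packet contains no selected line with probability at most $e^{-\theta s}=s^{-3r^2-1}$. There are $O(q)$ translates modulo $F_1$, so with probability $1-O(1/s)$ all of them contain a selected line. The expected total length of the selected curves in $\tilde\Sigma/F_1$ is $O(\theta q)$, and with probability at least $1/2$ this length is at most twice its expectation. Fix a selection for which both events occur, and let the walls be the selected lines. Take for $F'$ any finite-index characteristic subgroup of $F$ contained in $F_1$.
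\end{proof}

\noindent\emph{Proof of Proposition \ref{full flexible}.} Let $\Sigma'=\tilde\Sigma/F'$ and let $L\subset\Sigma'$ be the image of the walls. Let $N'$ be the cover of $N$ with group $\langle F',t^{2h}\rangle$. Its degree is $2hn$. We claim that for large $h$ the set
$$A=(\Sigma'-L)\times(-h,h)\subset N'$$
is $\ep$-full and flexible.

The product of a flat unit ball with $[0,1]$ has bounded hyperbolic diameter. For an integer $u$, the isometry $t^u$ of $\Sigma'\times\BR$ takes $L\times[u,u+1]$ to $\psi^u(L)\times[0,1]$. The curves of $\psi^u(L)$ have total length $O(h\lambda^{|u|-h}n)$, and each is at least as long as the systole of $\Sigma$. So $L\times[u,u+1]$ is covered by $O(h\lambda^{|u|-h}n)$ sets of bounded diameter. The sum over $|u|\le h-\sqrt h$ is $O(n)$. Each of the $O(\sqrt h)$ remaining slabs $\Sigma'\times[u,u+1]$ is covered entirely by $O(n)$ such sets. Hence the $1/\ep$-neighborhood of $N'-A$ has volume at most $C_\ep\sqrt h\,n$, with $C_\ep$ independent of $h$. Since $\Vol(N')=2hn\Vol(N)$, the set $A$ is $\ep$-full for large $h$.

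Conditions (1) and (4) of flexibility are clear. The \emph{regions} into which the walls cut $\tilde\Sigma$ are convex, so the components of $A$ are $\pi_1$-injective. Their groups are finitely generated and of infinite index in the fiber group. They are therefore quasiconvex by Scott and Swarup \cite{SS}. This is (2).

To prove (3), suppose that $g\ne1$ preserves both $D\times(-h,h)$ and $v(D'\times(-h,h))$, where $D$ and $D'$ are regions, $v\in\pi_1N'$, and the two sets are different. Then $g$ and $v^{-1}gv$ lie in $F'$ and preserve $D$ and $D'$ respectively. Choose an axis $\ell\subset\tilde\Sigma$ of $g$ containing a singular point, so that $\ell$ is a union of saddle connections. This axis stays at bounded distance from a $\langle g\rangle$-orbit in $D$, so it crosses no wall. By Lemma \ref{walls}(iii), all its saddle connections have slope in $(\lambda^{-2h},\lambda^{2h})$. The same is true of the axis $v^{-1}\ell$ of $v^{-1}gv$, where $v$ acts on $\tilde\Sigma$ through the first coordinate. If $v\in F't^{2hj}$, then $v^{-1}$ multiplies slopes by $\lambda^{4hj}$. It follows that $j=0$.

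Thus $D$ and $vD'$ are different regions, both preserved by $g$. Some wall $w$ separates them. Orbits of $\langle g\rangle$ in the two regions stay at bounded distance from each other, and hence from $w$. So an orbit in $D$ runs out to both ends of $w$. It then has points on both sides of any wall crossing $w$. Such a wall exists by Lemma \ref{walls}(ii), and this is a contradiction. \qed

\section{Approximate covers and transplanted handlebodies}

The fundamental group $\Gamma$ of a closed hyperbolic 3-manifold has property MD, by \cite[Theorem 1.4]{BT} and virtual fibering. This means that each of its measure preserving actions on a standard nonatomic probability space $X$ is a weak limit of actions factoring through finite groups. We use the following consequence, obtained by restricting a good approximation to a suitable orbit.

\smallskip
\noindent(MD) \emph{Let $c$ be a measurable coloring of $X$ with finitely many colors, $S\subset\Gamma$ a finite set, and $\eta>0$. There is a finite transitive $\Gamma$-set $Y$ with a coloring $c'$ such that, for all but a fraction $\eta$ of the $y\in Y$, some $x\in X$ satisfies $c'(\gamma y)=c(\gamma x)$ for every $\gamma\in S$.}

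\begin{lemma}\label{approximate} Let $M$ and $N$ be closed hyperbolic 3-manifolds and $\eta>0$. There are a fibered finite cover $M'$ of $M$, an $\eta$-full open set $U\subset M'$ disjoint from a fiber, and a map $f:U\to N$ of distortion at most $1+\eta$.
\end{lemma}

\begin{proof} Write $M=\Gamma\backslash\BH$ and $N=\Lambda\backslash\BH$. The group $\Gamma$ acts on the compact space $X=\Lambda\backslash\mathrm{Isom}^+(\BH)$ by $\gamma(\Lambda g)=\Lambda g\gamma^{-1}$, preserving Haar measure. A point $x=\Lambda g$ defines a local isometry $p_x:\BH\to N$ by $p_x(z)=\Lambda gz$, and $p_{\gamma x}\circ\gamma=p_x$.

Let $\Omega\subset\BH$ be an open ball containing the $2/\eta$-neighborhood of a compact fundamental domain $\Omega_0$ of $\Gamma$. Choose a smooth compactly supported function $\chi$ on $\BH$ with $\sum_\gamma\chi(\gamma z)=1$. Let $S$ consist of the identity and the finitely many $\gamma$ for which $\gamma\Omega$ meets the support of $\chi$.

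Given $\rho>0$, apply (MD) to a coloring whose color classes have very small diameter, and choose a point in each class. This gives a finite transitive $\Gamma$-set $Y$ and a map $\xi:Y\to X$ such that all but a fraction $\eta/2$ of the $y\in Y$ are \emph{good}, meaning that
$$d\big(\gamma^{-1}\xi(\gamma y),\xi(y)\big)<\rho\quad\text{for all }\gamma\in S.$$
The quotient $M_0=\Gamma\backslash(\BH\times Y)$ is a finite cover of $M$. Embed $N$ smoothly in a Euclidean space and put
$$\Phi(z,y)=\sum_{\gamma\in\Gamma}\chi(\gamma z)\,p_{\xi(\gamma y)}(\gamma z).$$
This map is $\Gamma$-invariant, so it is defined on $M_0$. For $z\in\Omega$ it equals $\sum_{\gamma\in S}\chi(\gamma z)\,p_{\gamma^{-1}\xi(\gamma y)}(z)$. For good $y$ the $C^1$ distance on $\Omega$ from $\Phi(\cdot,y)$ to $p_{\xi(y)}$ therefore tends to $0$ with $\rho$, uniformly in $y$.

Let $U_0\subset M_0$ be the image of $\Omega\times\{\text{good }y\}$. For small $\rho$, the composition of $\Phi$ with the nearest point retraction to $N$ is defined on $U_0$ and has distortion at most $1+\eta$. For good $y$, the points of $\Omega_0\times\{y\}$ have depth at least $2/\eta$ in $U_0$. Finally pass to a fibered cover of $M_0$, then to a cyclic cover of large degree, and delete one fiber from the preimage of $U_0$. The $1/\eta$-neighborhood of this fiber takes up less than a fraction $\eta/2$ of the volume.
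\end{proof}

Now let $C\subset N$ be a disjoint union of compact handlebodies $C_a$. Fix meridian discs cutting each $C_a$ into a ball $B_a$. The \emph{cells} of the interior $\cirC$ are the resulting open discs and open balls. The cells of a covering of $\cirC$ are their lifts.

\begin{proposition}\label{transplant} Let $M$ and $N$ be closed hyperbolic 3-manifolds. Suppose that $\cirC\subset N$ is flexible and $\delta$-full, with $\delta\le1/4$. There is a constant $K$ such that for every small $\eta>0$ there are

i) a finite cover $M'$ of $M$ and a flexible $200\delta$-full set $W\subset M'$;

ii) a covering $C^+\to\cirC$ of some finite degree $d$, with the lifted metric;

iii) an embedding $W\to C^+$ of distortion at most $1+\eta$, whose image is the complement of at most $K\eta d$ cells.
\end{proposition}

\begin{proof} We fix a large $R$ depending only on $C\subset N$, and then take $\eta$ much smaller than $1/R$ and $\delta$. To begin with, $R/100$ should exceed the diameter of $N$ and the diameters of the lifts of the $B_a$ to $\BH$. Let $f:U\to N$, with $U\subset M'$, be given by Lemma \ref{approximate}, and put $V=\Vol(M')$. Depth refers to $U$ unless stated otherwise. Implied constants do not depend on $\eta$.

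\smallskip
\emph{Tiles.} A \emph{tile of type $a$} is a lift through $f$ of the natural map $B_a\to N$, all of whose points have depth greater than $R$. By Lemma \ref{lifting}, if $x$ has depth greater than $2R$ and $b\in B_a$ maps to $f(x)$, then exactly one tile takes $b$ to $x$. The interiors of tiles are embedded and pairwise disjoint, and a tile of type $a$ has volume at least $\Vol(B_a)/8$. Let $n_a$ be the number of tiles of type $a$, and let $d=\max n_a$.

Call a tile \emph{shallow} if it contains a point of depth at most $3R$. There are $O(\eta V)$ shallow tiles. Mark an interior point in each $B_a$. Lifting a shortest path between two marked points gives an injection from the non-shallow tiles of one type to the tiles of another. Hence $d-n_a=O(\eta V)$ for every $a$.

In the same way, lifting a shortest path to a marked point shows that each point of $N$ has at most $d$ preimages of depth greater than $2R$. So for measurable $E\subset N$,
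\begin{equation}\label{preimage}
\Vol\{x:\depth_U(x)>2R,\ f(x)\in E\}\le 8d\,\Vol(E).
\end{equation}
Taking $E=N$ gives $V=O(d)$. Thus $n_a=(1-O(\eta))d$, and
\begin{equation}\label{lower}
V\ge\tfrac18\textstyle\sum_an_a\Vol(B_a)\ge d\,\Vol(N)/16.
\end{equation}

\smallskip
\emph{Completion.} Let $W$ be the union of the open tiles and of those lifts of open meridian discs which have a tile on both sides. It is open in $M'$. Crossing a cooriented meridian disc of $C_a$ defines a partial bijection of the set of tiles of type $a$, whose domain contains all non-shallow tiles. Add $d-n_a$ formal tiles and extend each partial bijection to a permutation of the resulting $d$-element set. Gluing $d$ copies of each $B_a$ by these permutations defines the covering $C^+\to\cirC$. By construction $W$ is $C^+$ with $O(\eta d)$ cells removed, and $f|W$ is the projection. This gives (ii) and (iii).

\smallskip
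\emph{Fullness.} Suppose that $\depth_U(x)>1/\eta$ and $\depth_{\cirC}(f(x))>1/\delta$. Then every point within $1/(2\delta)$ of $x$ has depth greater than $2R$ and maps into $\cirC$, so it lies in $W$. By (\ref{preimage}) and (\ref{lower}), the remaining points $x$ have volume at most $\eta V+8d\delta\Vol(N)\le(\eta+128\delta)V$. So $W$ is $200\delta$-full.

\smallskip
\emph{Flexibility.} Conditions (1) and (4) are clear. For the others we work in the universal covers. A \emph{chain} over $C$, or over $W$, is a sequence of lifted balls in which each is reached from the last by crossing a lifted disc, without backtracking. We identify a chain with its sequence of marked points. The flexibility of $\cirC$ has two consequences.

(a) Chains over $C$ are quasigeodesics, with uniform constants.

(b) For each $D$ there is $m$ such that, if a chain of $m$ balls over $C$ lies within distance $D$ of another chain over $C$, then the two have a ball in common.

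Here (a) is quasiconvexity. For (b), malnormality and quasiconvexity bound the diameter of the intersection of the $D$-neighborhoods of two different components of the preimage of $C$. So for large $m$ the two chains lie in one component. Its dual graph is a quasi-isometrically embedded tree, and in a tree a long geodesic which stays near a subtree must meet it.

By Lemma \ref{lifting}, $f$ lifts to a $2$-bilipschitz embedding on the ball of radius $R/4$ about any marked point over $W$, and this lift takes chains to chains. By (a), chains over $W$ are local quasigeodesics, with constants independent of $R$, on a scale tending to infinity with $R$. For large $R$ they are therefore global quasigeodesics with constants independent of $R$ \cite[Chapter 3]{CDP}. So each component of the preimage of $W$ has as dual graph a quasi-isometrically embedded tree. This proves (2).

Suppose that a nontrivial element of $\pi_1M'$ preserves two different components. Its axes in the two trees are chains with the same endpoints at infinity. They lie within a distance $D$ of each other, where $D$ is independent of $R$. Let $m$ be given by (b) for $2D$. Take $m$ consecutive balls of the first axis and a shortest piece of the second axis passing within $D$ of them all. For large $R$ both pieces lie in one ball of radius $R/4$ as above. By (b) their images have a ball in common, and hence so do the pieces themselves. This contradiction proves (3).
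\end{proof}

\section{From approximate covers to true covers}

\noindent\emph{Proof of Theorem \ref{main}.} Suppose first that the $M_j$ are closed. We show by induction on $k$ that the theorem holds for all $\ep$ with the $A_j$ flexible. The case $k=1$ is Proposition \ref{full flexible}.

Assume the result for $M_1,\dots,M_k$, and let $\delta$ be small compared with $\ep$. We have finite covers $N_j\to M_j$, flexible $\delta/2$-full sets $A_j\subset N_j$, and diffeomorphisms $\phi_j:A_1\to A_j$ of distortion at most $1+\delta$, with $\phi_1$ the identity. Remove an open collar of the ends of $A_1$ to obtain a compact union of handlebodies $C$. We take $C$ so large that each $\phi_j(\cirC)$ contains all points of depth at least $1$ in $A_j$. Then each $\phi_j(\cirC)$ is flexible and $\delta$-full.

Apply Proposition \ref{transplant} to $C\subset N_1$ and $M_{k+1}$, with $\eta\le\delta$. We get a finite cover $N_{k+1}^*$ of $M_{k+1}$, a flexible $200\delta$-full set $W\subset N_{k+1}^*$, and an embedding of $W$ in a degree $d$ covering $C^+$ of $\cirC$. By Corollary \ref{matching}(ii), for each $j\le k$ there is a cover $N_j^*\to N_j$, of degree $m_j$ say, in which the preimage of $\phi_j(\cirC)$ covers $C^+$ with degree $m_j/d$. Let $W_j\subset N_j^*$ be the part lying over $W$.

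The set $W_j$ is obtained from the preimage of $\phi_j(\cirC)$ by deleting discs and then discarding some ball components. So it is flexible, by Lemma \ref{permanence}. At most $K\eta m_j$ cells are deleted. Their diameters are bounded independently of $\eta$, while $\Vol(N_j^*)=m_j\Vol(N_j)$. Hence $W_j$ is $2\delta$-full if $\eta$ is small enough. The covering $W_j\to W$ has distortion at most $(1+\delta)^2$.

Put $W_{k+1}=W$ and apply Corollary \ref{matching}(i). We obtain finite covers of $N_1^*,\dots,N_{k+1}^*$ in which the preimages of the $W_j$ are isomorphic coverings of $W$. These preimages are flexible and $200\delta$-full, and the isomorphisms between them have distortion at most $(1+\delta)^4$. This completes the induction.

Now let $M$ be cusped and $\delta>0$. We claim that there is a closed hyperbolic 3-manifold $P$ such that every finite cover $P'$ of $P$ has a $\delta$-full subset which is diffeomorphic, with distortion at most $1+\delta$, to a $\delta$-full subset of a finite cover of $M$.

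Truncate the cusps so far out that the resulting compact manifold $M^0$ has $\delta/4$-full interior. Let $M(m)$ be the orbifold obtained by $(m,0)$ filling on every cusp. By Thurston's hyperbolic Dehn surgery theorem \cite{Th}, $M(m)$ is hyperbolic for large $m$ and $\Vol(M(m))\to\Vol(M)$. Moreover the inclusion $M^0\to M(m)$ is isotopic to embeddings whose distortion tends to $1$. For large $m$, a point of depth greater than $4/\delta$ in the interior of $M^0$ is sent to a point of depth greater than $1/\delta$ in the interior of the image. The images of these points make up all but a fraction $\delta$ of $M(m)$. Fix such an $m$. By Selberg's lemma $M(m)$ has a finite manifold cover $P$. In any finite cover $P'$ of $P$ the preimage of $M^0$ is a link exterior, hence a connected cover of $M^0$. It extends to a finite cover of $M$. This proves the claim.

Choose such a $P_j$ for each cusped $M_j$, and put $P_j=M_j$ otherwise. The closed case gives covers $P_j'$ with $\delta$-full subsets which are identified with distortion at most $1+\delta$. Restrict to the points which lie, for every $j$, in the subset of $P_j'$ provided by the claim, and carry the result to the covers of the $M_j$. By repeated use of Lemma \ref{fullness} we get $K_k\delta$-full sets, where $K_k$ depends only on $k$. The distortion between any two of them is at most $(1+\delta)^4$. Now take $\delta$ small. \qed

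\section{Volume and complexity}

In both proofs below $M$ and $N$ are closed, and $\phi:A\to B$ is a diffeomorphism of distortion at most $1+\delta$ between $\delta$-full subsets of finite covers $M'$ and $N'$. Put $V=\Vol(M')$, and note that $\Vol(N')/V\to1$ as $\delta\to0$. Implied constants do not depend on $\delta$.

\medskip
\noindent\emph{Proof of Corollary \ref{triangulations}.} Fix $R$ much larger than the diameters of the tetrahedra of $\tau$. Let $J$ be the union of the tetrahedra of the lifted triangulation which lie at depth greater than $R$ in $A$. It omits $O(\delta V)$ tetrahedra.

Map the vertices of $J$ by $\phi$ and straighten the simplices. By the Arzel\`a--Ascoli theorem, as $\delta\to0$ the lifts of $\phi$ to the $R/4$-balls about points of $J$ become uniformly close to isometries. A small perturbation of the vertices of a geodesic triangulation is again a triangulation. So for small $\delta$ the straightened map is injective on balls of a fixed radius. Being uniformly close to $\phi$, it is an embedding. For the same reason its image $J^*$ contains every point of depth greater than $4R$ in $B$.

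Lift a fixed geodesic triangulation of $N$ to $N'$. Only $O(\delta V)$ of its tetrahedra meet $N'-J^*$. Cut each of these along the face planes of the boundedly many tetrahedra of $J^*$ which meet it, and keep the convex pieces outside $J^*$. Each piece has boundedly many faces and meets boundedly many other pieces and tetrahedra of $J^*$. Refine the faces so that they match, and triangulate by coning in order of increasing dimension. This creates $O(\delta V)$ tetrahedra and alters only the $O(\delta V)$ tetrahedra of $J^*$ which meet its frontier. Since the lift of $\tau$ has a fixed positive multiple of $V$ tetrahedra, the result follows for small $\delta$. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{length}.} It suffices to show that
\begin{equation}\label{compare}
\frac{T_\infty(\pi_1M)}{\Vol(M)}\le\frac{T(\pi_1N)}{\Vol(N)}
\end{equation}
for all closed $M$ and $N$. Indeed, letting $N$ run over the finite covers of a given manifold and using symmetry, we see that the left side is a constant $\kappa$. Cooper's inequality $\Vol(N)\le\pi T(\pi_1N)$ \cite{Co} gives $\kappa\ge1/\pi$.

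Define the \emph{weight} of a finite 2-complex as the sum of $\max(l-2,0)$ over its 2-cells, where $l$ is the length of the attaching path. Collapsing a maximal tree shows that the weight of a connected complex bounds the presentation length of its fundamental group. Let $Z$ be a presentation complex of $\pi_1N$ of weight $T(\pi_1N)$, with a piecewise smooth map $Z\to N$ inducing an isomorphism on $\pi_1$. Let $Z'\to N'$ be its lift. Choose $a>1$ such that $a/4$ exceeds the diameter of $N$ and the lengths of the images of the edges. Choose $\ell\ge1$ such that vertices of the universal cover $\tilde Z$ whose images are within $8a$ in $\BH$ are joined by a path of at most $\ell$ edges. Loops of at most $3\ell$ edges in $\tilde Z$ bound discs whose images have bounded diameter. Fix $R$ much larger than this bound and than $\ell a$.

We build a $\pi_1M'$-invariant complex $J$ mapping to $\BH$. Depth refers to $A$. Start with the cells of $Z'$ which map into $B$ and which $\phi^{-1}$ carries to depth greater than $R$, lifted to $\BH$. Add as vertices the lifts of a maximal $1$-separated subset of $\{\depth\le R+a\}\subset M'$. Join by a new edge any two vertices of depth at most $3R$ at distance at most $4a$. Attach a new 2-cell along each loop of at most $3\ell$ edges whose vertices have depth at most $4R$. There are $O(\delta V)$ orbits of new cells. So $J/\pi_1M'$ has weight at most $[N':N]\,T(\pi_1N)+O(\delta V)$.

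By Lemma \ref{lifting} and the choice of $R$, the vertices of $J$ are $a$-dense, any two within distance $4a$ are joined by a path of at most $\ell$ edges, and every loop of at most $3\ell$ edges is null-homotopic in $J$. In the last two statements the new cells take care of small depth, and at larger depth $J$ is locally a copy of $\tilde Z$.

The Rips complex at scale $4a$ of an $a$-dense subset of $\BH$ is connected and simply connected. By the previous paragraph, the identity on vertices extends to a map from its 2-skeleton to $J$. Every edge of $J$ is homotopic rel endpoints to the image of a Rips edge or to a constant path. So $J$ is connected and simply connected, and
$$T(\pi_1M')\le[N':N]\,T(\pi_1N)+O(\delta V).$$
Divide by $V$ and let $\delta\to0$ to obtain (\ref{compare}). \qed

\section{Examples}

\begin{example} The Whitehead link complement is one of the three hyperbolic Mom-2 manifolds of \cite{GMM}, and it is made from a single regular ideal octahedron. By Theorem \ref{main}, every hyperbolic 3-manifold has a finite cover which agrees on an $\ep$-full set, up to distortion $1+\ep$, with a finite cover of this one manifold. This applies to closed manifolds, such as the Weeks manifold, and to non-arithmetic ones.
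\end{example}

\begin{example} Let $M_1$ be the Whitehead link complement and $M_2$ the figure-8 knot complement. Their invariant trace fields are $\BQ(i)$ and $\BQ(\sqrt{-3})$ \cite{MR}, so they are incommensurable. By Mostow--Prasad rigidity we cannot have $A_j=M_j'$ for both $j$ in Theorem \ref{main}.

Nor can $A_1$ and $A_2$ be isometric, as soon as $\ep<1/2$. The function $\min(\depth_{A_1},1)$ has Rayleigh quotient at most $\ep/(1-\ep)<1$, and hence so does its restriction to some component of $A_1$. Let $H<\pi_1M_1$ be the holonomy group of that component. The component lifts to $H\backslash\BH$, so the spectrum of $H\backslash\BH$ begins below $1$. By \cite{Su} the critical exponent of $H$ exceeds $1$. Thus $H$ is non-elementary and preserves no circle, so its invariant trace field is not real. An isometry $A_1\to A_2$ would conjugate $H$ into $\pi_1M_2$. This field would then lie in $\BQ(i)\cap\BQ(\sqrt{-3})=\BQ$, a contradiction.
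\end{example}

\end{document}
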